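# Compactly supported Wannier bases for strictly local free-fermion ground states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We decide in which dimensions every periodic projection of finite range on $\mathbb Z^d$ is spanned by orthonormal Wannier functions of compact support. If the unit cell may be enlarged, this holds precisely when $d$ is even or $d\le3$. In odd dimension $d\ge5$, there is a complete obstruction in $\mathbb Z/2^{(d-3)/2}$, which is invisible to topological $K$-theory and takes all its values. This follows from a classification of strictly local ground states up to the addition of atomic bands. For $d=2$, neither a larger cell nor additional bands are needed. This solves the unitary extension problem in two variables: every compactly supported orthonormal scaling function on $\mathbb R^2$ has compactly supported orthonormal wavelets.

## 1 Introduction

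Wannier functions express a filled band of a crystal in terms of localised orbitals, and their decay reflects the topology of the band. Exponential decay is well understood. For periodic insulators in two and three dimensions, it is possible exactly when the Chern numbers vanish [19], and Bols [5] has recently removed the periodicity assumption on $\mathbb Z^2$.

The strongest form of localisation is compact support. If a band has an orthonormal basis of compactly supported Wannier functions, then its projection has finite range, or is *strictly local*. Our subject is the converse: *does every periodic strictly local projection have such a basis?*

The known topological obstructions do not decide this. Chen–Mazaheri–Seidel–Tang [6] showed that a strictly local projection has zero Chern number; see [3] for a recent result on frustration-free models. Dubail–Read [8] and Read [23] used algebraic $K$-theory to study compactly supported Wannier functions that need not be orthogonal. Orthonormal bases were taken up by Sathe–Harper–Roy [25], whose work is the closest to ours. They proved the converse for $d=1$, allowing a supercell. In higher dimensions, they obtained it under additional hypotheses, and constructed hybrid functions compactly supported along one axis. To our knowledge, the general case has remained open for every $d\ge2$.

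A special case is older. The *unitary extension problem* of wavelet theory asks whether a unit vector of trigonometric polynomials is a column of a unitary matrix of trigonometric polynomials. This is true in one variable [15]. In several variables, the Quillen–Suslin theorem gives an invertible completion [12], but the existence of a unitary one is a long-standing question, see [14]. Caution is suggested by Parimala's discovery [20] of non-trivial positive definite forms over $\mathbb R[x,y]$.

Alldridge–Max–Zirnbauer [1] describe ground states by Clifford relations in an algebra of controlled operators, and compute the boundary image of a bulk class by compressing to a half-space. We use similar compressions, but *before* the algebra is completed to a C\*-algebra. Compression then gives exact algebraic information. Moreover, the algebraic and the topological passage from bulk to boundary differ by powers of two, and this discrepancy produces a new invariant.

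In Section 2, we translate the question into one on positive definite Hermitian forms over Laurent polynomial rings.

Section 3 exploits compressions. For $d=2$, they yield an orthonormal basis that is rational in the boundary momentum. We remove its poles by an argument modelled on strong approximation [13]. This answers the question affirmatively for the original unit cell, over both $\mathbb R$ and $\mathbb C$ (Theorem 1). In any dimension, we show that additional atomic bands can be traded for a supercell (Proposition 2).

In Section 4, we attach to each strictly local ground state a secondary class in a finite quotient of $K^1(\mathbb T^d)$. Clifford generators give a non-trivial example in dimension five. Here we use the signature of Gelfand–Mishchenko [9] and the Novikov–Ranicki splitting theorem [21]. Haah [10] has used related Witt groups to classify Clifford cellular automata.

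The main result, in Section 5, is that the secondary class is a complete stable invariant (Theorem 3). With supercells allowed, the question therefore has a positive answer if and only if $d$ is even or $d\le3$ (Corollary 2). The application to wavelets is Corollary 3. Section 6 discusses the obstruction and what remains open.

## 2 Strictly local bulk systems

### 2.1 From controlled operators to Hermitian forms

Let $R:=\mathbb K[z_1^{\pm1},\dots,z_d^{\pm1}]$. We take $\mathbb K=\mathbb C$, except where $\mathbb K=\mathbb R$ is expressly allowed. The Fourier transform identifies $M_N(R)$ with the translation-invariant operators of finite range on $\ell^2(\mathbb Z^d)\otimes\mathbb K^N$. The adjoint $*$ transposes matrices, conjugates coefficients and inverts the variables. Inequalities between matrices are understood pointwise on the torus $\mathbb T^d$.

In the terminology of [1], a charge-conserving invariant quasi-particle vacuum is a unitary $J$ with $J^2=-1$. We work with the projection $P=\frac12(1-iJ)$.

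**Definition 1 (Compact Wannier bases).** A *strictly local ground state* is a matrix $P=P^*=P^2\in M_N(R)$. Let $\Lambda\subseteq\mathbb Z^d$ be a sublattice of finite index. A *compact Wannier basis for $\Lambda$* is a finite set of finitely supported vectors whose $\Lambda$-translates form an orthonormal basis of the range of $P$.

For $\Lambda=\mathbb Z^d$, this amounts to a matrix $W$ over $R$ with $W^*W=1$ and $WW^*=P$.

We shall use three classical facts.

* **(F1)** Over any field $\mathbb K$, finitely generated projective $R$-modules are free [26]. Moreover, $K_1(R)=R^\times$, and the units are the monomials $cz^m$, $c\neq0$ [4].
* **(F2)** If $G\in M_n(R)$ and $G>0$, then $G=X^*X$ for some *rectangular* matrix $X$ over $R$ [7].
* **(F3)** If in addition $d=1$, then $G=F^*F$ for a square matrix polynomial $F$ which is invertible on the closed unit disc [24].

**Definition 2 (Forms).** A *form* is a free $R$-module of finite rank with a Hermitian sesquilinear pairing whose Gram matrix $G$ is invertible over $R$. It is *positive* if $G>0$. We write $\cong$ for isometry and $\perp$ for orthogonal sum. The form with Gram matrix $\operatorname{diag}(1_n,-1_k)$ is denoted by $I_{n,k}$, and $I_n:=I_{n,0}$ is called *trivial*.

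A free submodule with invertible Gram matrix splits off orthogonally. By (F1), every orthogonal summand of a form is again a form.

**Proposition 1.** *Let $\mathbb K=\mathbb R$ or $\mathbb C$. For a strictly local ground state $P$, the module $M_P:=PR^N$ is a positive form. It is trivial if and only if $P$ has a compact Wannier basis for $\mathbb Z^d$. For $\mathbb K=\mathbb C$, every positive form is isometric to some $M_P$.*

*Proof.* The module $M_P$ is an orthogonal summand of $I_N$, hence a positive form. The columns of $W$ are an orthonormal $R$-basis of $M_P$ exactly when $W^*W=1$ and $WW^*=P$. Given a positive form with Gram matrix $G$, write $G=X^*X$ by (F2) and set $P:=XG^{-1}X^*$. Then $X$ is an isometry onto $M_P$. ∎

### 2.2 Stacking and supercells

Adding $m$ filled atomic bands replaces $P$ by $P\oplus1_m$ and $M_P$ by $M_P\perp I_m$.

**Definition 3 (Stable equivalence).** Positive forms $M,M'$ are *stably equivalent* if $M\perp I_m\cong M'\perp I_{m'}$ for some $m,m'$. The set of classes is denoted by $\mathcal S_d$.

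This is an Abelian group under $\perp$, because $M_P\perp M_{1-P}$ is trivial.

The ring $R$ is free over the group ring $R'$ of $\Lambda$, with a basis of coset representatives. Thus any matrix $y$ or form $M$ over $R$ gives a larger one over $R'$, denoted by $\operatorname{res}y$ or $\operatorname{res}M$. This operation respects products, adjoints and orthogonal sums. A compact Wannier basis for $\Lambda$ exists if and only if $\operatorname{res}M_P$ is trivial.

## 3 Compression to half-spaces and cubes

In Subsections 3.1 and 3.2, we allow $\mathbb K=\mathbb R$ or $\mathbb C$ and take $d=2$. The variable $z$ is normal to the boundary and $w$ is parallel to it.

### 3.1 Factorisation over the boundary

Let $\mathcal O\subseteq\mathbb K(w)$ be the ring of rational functions without poles on the unit circle. The next lemma is a rational version of the hybrid Wannier functions of [25]. Since $G^{-1}$ has finite range, the half-space problem for $G$ reduces to a slab.

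**Lemma 1.** *Let $G\in\mathrm{SL}_n(R)$, $G>0$. There is $Y\in\mathrm{SL}_n(\mathcal O[z])$ with $Y^*GY=G(1,w)$. If $G$ is independent of $w$, so is $Y$.*

*Proof.* Write $G=\sum_jG_j(w)z^j$, and let $r$ bound the exponents of $z$ in $G^{-1}$. For $|w|=1$, the Toeplitz matrix $(G_{a-b})_{0\le a,b\le r}$ is a compression of $G$, so it is positive definite. Hence the system
$$\sum_{b=0}^rG_{a-b}X_b=\delta_{a0}1_n\qquad(0\le a\le r)\tag{1}$$
has a unique solution, with entries in $\mathcal O$. Set $X:=\sum_bX_bz^b$.

Fix $w$ on the circle and write $G=F^*F$ as in (F3). The polynomial $\det F$ has no zeros in the closed disc and has modulus one on the circle. It is therefore constant, and $\tilde X:=F^{-1}(F(0)^*)^{-1}$ is a polynomial in $z$. We have
$$G\tilde X=F^*(F(0)^*)^{-1}\in1+z^{-1}M_n(\mathbb C[z^{-1}]).$$
Multiplying by $G^{-1}$ shows that $\tilde X$ has degree at most $r$. It thus solves (1), and $\tilde X=X$.

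It follows that $X^*GX$ and $\det X$ are independent of $z$, and that $\det X\ne0$. This holds for every $w$ on the circle, so $\det X\in\mathcal O^\times$. Take $Y:=X\cdot X(1,w)^{-1}$. ∎

### 3.2 Removing the poles

We shall correct $Y$ by unitary matrices. These can be prescribed freely at finitely many points of the punctured disc.

**Lemma 2.** *Let $p\in\mathbb K[w]$ have all its zeros in $0<|w|<1$, and set $Q:=\mathbb K[w^{\pm1}]/(p)$. Every element of $\mathrm{SL}_2(Q)$ is the reduction of some $u\in\mathrm{SL}_2(\mathbb K[w^{\pm1}])$ with $u^*u=1$.*

*Proof.* The finite-dimensional algebra $Q$ is a product of local rings. So the real Lie group $\mathrm{SL}_2(Q)$ is generated by elementary matrices and is connected. For $b\in\mathbb K[w^{\pm1}]$, set
$$\xi(b):=\begin{pmatrix}0&b\\-b^*&0\end{pmatrix}.$$
If $b=cw^m$ with $|c|=1$, then $\exp(t\xi(b))=\cos t+\xi(b)\sin t$ is a unitary Laurent polynomial of determinant one. The group of reductions therefore contains the connected Lie subgroup whose Lie algebra is generated by these $\xi(b)$ modulo $p$.

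By real linearity, this Lie algebra contains the reduction of every $\xi(b)$. Since $p$ and $p^*$ are coprime, $b$ and $b^*$ can be prescribed independently modulo $p$. So it contains all off-diagonal matrices, and these generate $\mathfrak{sl}_2(Q)$. ∎

**Theorem 1 (Two dimensions).** *Let $d=2$ and $\mathbb K=\mathbb R$ or $\mathbb C$. Every positive form is trivial. Hence, every strictly local ground state has a compact Wannier basis for $\mathbb Z^2$, with coefficients in $\mathbb K$.*

*Proof.* Let $G$ be the Gram matrix. Its determinant is a positive unit of $R$, hence a constant, and we may assume it is $1$. Apply Lemma 1 to the one-variable matrix $G(1,w)$, and then change basis by $G(1,1)^{-1/2}$. This reduces us to the case $G(1,w)=1$. A second application gives $Y\in\mathrm{SL}_n(\mathcal O[z])$ with $Y^*GY=1$.

Choose a non-constant $p\in\mathbb K[w]$, with zero set $Z$ in the punctured open disc, such that all poles of $Y$ in $\mathbb C^\times$ lie in $Z\cup Z^*$. Here, $Z^*:=\{1/\bar\lambda\mid\lambda\in Z\}$. Let $\mathcal U$ be the group of all $U\in\mathrm{SL}_n(\mathbb K(w)[z^{\pm1}])$ with $U^*U=1$ whose poles in $\mathbb C^\times$ lie in $Z\cup Z^*$.

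For a matrix over $\mathbb K(w)[z^{\pm1}]$, let $\operatorname{ord}$ be the least order of vanishing of any of its coefficients at any point of $Z$. Since $\operatorname{ord}(AB)\ge\operatorname{ord}A+\operatorname{ord}B$, multiplication is continuous in the resulting topology. We claim that $\mathcal U$ is dense in $\mathrm{SL}_n(\mathbb K(w)[z^{\pm1}])$.

The ring $\mathbb K(w)[z^{\pm1}]$ is Euclidean. It thus suffices to approximate an elementary $2\times2$ matrix with upper right entry $fz^m$, where $f\in\mathbb K(w)$. The function $\beta:=p/p^*$ vanishes on $Z$ and satisfies $\beta^*\beta=1$. Write $f=\beta^{-l}f_0$ with $f_0$ regular on $Z$. By Lemma 2, there are unitary Laurent polynomials $u_\nu$ of determinant one with
$$u_\nu\equiv\begin{pmatrix}1&f_0\\0&1\end{pmatrix}\pmod{p^\nu}.$$
Their conjugates by the unitary $\operatorname{diag}(\beta^{-l}z^m,1)$ have only the permitted poles, and they converge to the required matrix as $\nu\to\infty$. This proves the claim.

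Choose $U\in\mathcal U$ so close to $Y^{-1}$ that $A:=YU$ is regular on $Z$. Then $\det A=1$ and $A^*GA=1$. The matrix $A^*$ is regular on $Z^*$ and has determinant one. Hence $A=G^{-1}(A^*)^{-1}$ is regular on $Z^*$, too. So $A$ has no poles in $\mathbb C^\times$, that is, $A\in\mathrm{SL}_n(R)$. ∎

### 3.3 Trading atomic bands for a supercell

We return to arbitrary $d$. Cutting the lattice into large cubes shows that additional bands are needed only near their faces.

**Proposition 2.** *If $M_P$ is stably trivial, then $P$ has a compact Wannier basis for $L\mathbb Z^d$, for some $L\ge1$.*

*Proof.* Assume $P\ne0$. Its range contains a finitely supported unit vector, whose translates under some $L_0\mathbb Z^d$ have disjoint supports. Passing to that lattice, we may assume that $M_P\cong M'\perp I_1$.

Then $M'$ is stably trivial, say $M'\perp I_m\cong I_N$. Let $v_1,\dots,v_m\in R^N$ be the images of the basis of $I_m$. Their translates $v_{a,x}$, $x\in\mathbb Z^d$, are orthonormal. For some $r$, each $v_{a,x}$ is supported within sup-distance $r$ of $x$. Set
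$$C:=\{0,\dots,L-1\}^d,\qquad C^\circ:=\{r,\dots,L-1-r\}^d.$$

Over the group ring $R'$ of $L\mathbb Z^d$, consider the orthogonal complement in $\operatorname{res}I_N$ of the $v_{a,x}$ with $x\in C^\circ$. These vectors lie in the finite-dimensional Hilbert space $\ell^2(C)\otimes\mathbb C^N$ and extend to an orthonormal basis of it. So the complement is trivial. On the other hand, it equals $\operatorname{res}M'\perp I_b$, where
$$b=m\bigl(L^d-(L-2r)^d\bigr).$$
For large $L$, we have $b\le L^d$. Then $\operatorname{res}M_P\cong\operatorname{res}M'\perp I_{L^d}$ is trivial. ∎

## 4 Indefinite forms and bulk invariants

### 4.1 The signature class

The ring $K^*(\mathbb T^d)$ is the exterior algebra on the classes $t_a:=[z_a]\in K^1(\mathbb T^d)$. We write $t_I$, $I\subseteq\{1,\dots,d\}$, for its monomial basis. If $E$ is the range of a continuous projection $q$, then $[E]\,t_a=[z_aq+1-q]$.

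**Definition 4 (Signature class [9]).** Let $H$ be a continuous invertible Hermitian matrix function on $\mathbb T^d$, with positive and negative spectral bundles $E_\pm$. We set
$$\Sigma(H):=[E_+]-[E_-]\in K^0(\mathbb T^d).$$

This class is invariant under homotopy and change of basis, and it is additive and multiplicative. Let $W(R)$ be the Witt ring of forms modulo the $I_{k,k}$. By (F1), and because $\frac12\in R$, this is the usual Witt ring. We obtain a ring homomorphism $\Sigma:W(R)\to K^0(\mathbb T^d)$.

Our basic example depends on two variables $\zeta,u$. Put $\tau:=\frac14(2-\zeta-\zeta^{-1})$ and $\sigma:=\frac1{4i}(\zeta-\zeta^{-1})$, so that $\sigma^2=\tau(1-\tau)$. The Hermitian matrix
$$\theta(\zeta,u):=\begin{pmatrix}\sigma&1-\tau+\tau u\\1-\tau+\tau u^{-1}&\sigma(u+u^{-1}-2)\end{pmatrix}\tag{2}$$
has determinant $-1$. It therefore stays invertible when any invertible matrix is substituted for $u$.

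**Lemma 3.** *There is a sign $\varepsilon$ such that for all continuous $u:\mathbb T^d\to\mathrm U(n)$,*
$$\Sigma(\theta(z_0,u))=2\varepsilon\,t_0\,[u]\in K^0(\mathbb T\times\mathbb T^d).$$

*Proof.* On the half-circle $\sigma\ge0$, the upper left block of (2) is non-negative. So the projection onto the second summand of $\mathbb C^n\oplus\mathbb C^n$ is injective on $E_-$. On the half-circle $\sigma\le0$, the lower right block is non-negative, and the first projection is injective on $E_-$.

At $z_0=1$, the fibre of $E_-$ is $\{(-\xi,\xi)\}$. At $z_0=-1$, it is $\{(-u\xi,\xi)\}$. Thus $E_-$ has rank $n$ and clutching function $u$. This means $[E_-]=n-\varepsilon t_0[u]$, with a sign fixed by orientation conventions. Finally, $\Sigma=2n-2[E_-]$. ∎

For a form or Witt class $\Theta$ in two variables and $I=\{i_1<\dots<i_{2j}\}$, write
$$\Theta_I:=\Theta(z_{i_1},z_{i_2})\otimes\dots\otimes\Theta(z_{i_{2j-1}},z_{i_{2j}}),\qquad\Theta_\varnothing:=1.$$

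**Theorem 2 (Novikov, Ranicki).** *There is a Witt class $\Theta$ in two variables such that, for every $d$, the $\Theta_I$ with $|I|$ even form a $\mathbb Z$-basis of $W(R)$.*

This is the Laurent splitting theorem [21], in its product form [17, 22]. For a ring $B\ni\frac12$ with involution, that theorem states
$$L^n_h(B[z^{\pm1}])\cong L^n_h(B)\oplus L^{n-1}_p(B),$$
where the second summand is embedded by multiplication with the symmetric signature of the circle. For our rings, the decorations agree by (F1), multiplication by $i$ makes the groups $2$-periodic, and $L^0=W$. Iterating from $L^0(\mathbb C)=\mathbb Z$ and $L^1(\mathbb C)=0$ gives the statement, with $\Theta$ the product of two circle classes.

**Proposition 3.** *The map $\Sigma$ is injective on $W(R)$. Its image is spanned by the classes $\Sigma(\theta_I)=\pm2^{|I|/2}t_I$, with $|I|$ even.*

*Proof.* For a form of rank $n$, we have $\Sigma=n-2[E_-]$. Hence $\Sigma(\Theta)\in\mathbb Z+2\mathbb Zt_1t_2$. By Lemma 3, $\Sigma(\theta)=\pm2t_1t_2$. Writing $\theta=a+b\Theta$ in the Witt ring, we find $b=\pm1$. So the $\theta_I$ are obtained from the $\Theta_I$ by a triangular change of basis. Their images follow by multiplicativity and are linearly independent. ∎

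These powers of two are familiar from the family signature formula used by Lusztig [16].

### 4.2 Negative frames and pseudo-unitary matrices

Let $\mathrm U(N,k;R)$ be the isometry group of $I_{N,k}$, and put $\eta:=\operatorname{diag}(1_N,-1_k)$. We denote the blocks of an isometry $g$ by $g_{\pm\pm}$.

**Definition 5 (Negative frames).** A *negative frame* in $I_{N,k}$ is a matrix $e=\binom xy$ over $R$, with blocks of sizes $N\times k$ and $k\times k$, such that
$$y^*y-x^*x=1.\tag{3}$$
Then $y$ is invertible at each point of $\mathbb T^d$, and we set $[e]:=[y]\in K^1(\mathbb T^d)$. The *standard frame* is $e_0:=\binom01$.

The complement $e^\perp$ is a positive form of rank $N$. We may *pad* a frame by adding zero rows to $x$, or by replacing $(x,y)$ with $((x,0),\,y\oplus1)$. This preserves $[e]$ and changes $e^\perp$ at most by a trivial summand.

**Lemma 4.** *For $g\in\mathrm U(N,k;R)$, we have $[ge]=[g_{--}]+[e]$.*

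*Proof.* The lower block of $ge$ is
$$g_{--}\bigl(1+(g_{--}^{-1}g_{-+})(xy^{-1})\bigr)y.$$
The two inner factors are strict contractions, by $g\eta g^*=\eta$ and (3). So the middle term is homotopic to $1$ through invertible matrices. ∎

In particular, the classes $[g_{--}]$, for all $N,k$ and $g$, form a subgroup $\Gamma\subseteq K^1(\mathbb T^d)$.

**Proposition 4.** *The group $\Gamma$ is spanned by the $t_a$ and by the classes $2^{j-1}t_I$ with $|I|=2j+1\ge3$.*

*Proof.* We first realise these classes. Let $H$ be the Gram matrix of a form of rank $n$, and set
$$A:=\tfrac12(H+1),\qquad B:=\tfrac12(H-1),\qquad\phi:=\begin{pmatrix}A&B\\B&A\end{pmatrix}.$$
Then $\phi^*\eta\phi=H\oplus(-H)$. Hence $g:=\phi\operatorname{diag}(1,z_a)\phi^{-1}$ belongs to $\mathrm U(n,n;R)$, and
$$g_{--}=H^{-1}(z_aA^2-B^2).$$
This expression is invertible for any continuous invertible Hermitian $H$. Deforming $H$ to its sign, we find $[g_{--}]=[E_+]\,t_a$. For $H=1$, this is $t_a$. For $H=\theta_{I'}$ with $|I'|=2j\ge2$, it is $2^{j-1}(1\pm t_{I'})t_a$. So $\Gamma$ contains all the stated classes.

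Conversely, let $g\in\mathrm U(N,k;R)$. Introduce a further variable $z_0$ and set
$$H_g:=(\eta\oplus\eta)\,\theta(z_0,g).$$
This matrix is Hermitian because $g^*\eta=\eta g^{-1}$, and it is invertible over $R[z_0^{\pm1}]$.

The polar decomposition deforms $g$, through continuous $\mathrm U(N,k)$-valued maps, to a map $g_+\oplus g_-$ with values in $\mathrm U(N)\times\mathrm U(k)$. Along the way, $H_g$ remains invertible and Hermitian, and $g_{--}$ remains invertible. By Lemma 3,
$$\Sigma(H_g)=2\varepsilon t_0\bigl([g_+]-[g_-]\bigr)=2\varepsilon t_0\bigl([g]-2[g_{--}]\bigr).$$
By (F1), $[g]$ lies in the span of the $t_a$. Thus, if $|I|=2j+1\ge3$ and $c_I$ is the coefficient of $t_I$ in $[g_{--}]$, then the coefficient of $t_0t_I$ in $\Sigma(H_g)$ is $\pm4c_I$. Proposition 3, in $d+1$ variables, shows that it is divisible by $2^{j+1}$. Hence $2^{j-1}$ divides $c_I$. ∎

### 4.3 From ground states to secondary classes

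A *presentation* of a positive form $M$ is a negative frame $e$ with $e^\perp\cong M\perp I_m$ for some $m$.

**Proposition 5.** *Every positive form $M$ has a presentation $e$. The class $[e]$ modulo $\Gamma$ depends only on the stable equivalence class of $M$.*

*Proof.* If $M$ has rank $n$, then $\Sigma(M)=n=\Sigma(I_n)$. By Proposition 3, $M\perp I_{k,k}\cong I_{n+k,k}$ for some $k$. The images of the $k$ negative basis vectors form a presentation.

Let $e,e'$ present stably equivalent forms. After padding, they lie in the same $I_{N,k}$ and have isometric complements. An isometry $e^\perp\cong e'^\perp$ extends to $g\in\mathrm U(N,k;R)$ with $ge=e'$. By Lemma 4, $[e']-[e]\in\Gamma$. ∎

**Definition 6 (Secondary class).** We define a homomorphism
$$\kappa:\mathcal S_d\longrightarrow K^1(\mathbb T^d)/\Gamma,\qquad\kappa(M):=[e]+\Gamma,$$
and write $\kappa(P):=\kappa(M_P)$. For odd $d\ge5$, the coefficient of $t_1\cdots t_d$ is the *strong invariant*
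$$\kappa_{\mathrm s}(P)\in\mathbb Z/2^{(d-3)/2}.$$
For all other $d$, we set $\kappa_{\mathrm s}:=0$. The remaining coefficients are the *weak invariants*.

**Example 1 (A Clifford ground state).** Let $d=2j+1\ge5$. Choose anti-commuting Hermitian unitaries $\gamma_1,\dots,\gamma_d$ on $\mathbb C^{2^j}$. With $z_a=e^{ik_a}$, consider the Wilson–Dirac symbol
$$y:=\mu+i\sum_a\gamma_a\sin k_a,\qquad\mu:=\sum_a(1-\cos k_a)-1.$$
Expanding the square gives an identity known from lattice gauge theory [11]:
$$y^*y=1+2\sum_{a<b}(1-\cos k_a)(1-\cos k_b).$$
So (3) holds if $x$ is the column of scalar blocks $2^{-1/2}(1-z_a)(1-z_b)$, $a<b$.

The normalised vector $(\mu,\sin k_1,\dots,\sin k_d)$ defines a map $\mathbb T^d\to S^d$. It has degree $\pm1$, since $k=0$ is the only preimage of $(-1,0,\dots,0)$ and is non-degenerate. The Clifford map $S^d\to\mathrm U(2^j)$ generates $K^1(S^d)$ [2], whence $[y]=\pm t_1\cdots t_d$.

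By Proposition 1, $e^\perp\cong M_P$ for a strictly local ground state $P$. It satisfies $\kappa_{\mathrm s}(P)=\pm1$.

## 5 Classification of strictly local ground states

We now show that the secondary class is the only stable obstruction.

**Theorem 3 (Stable classification).** *For every $d$, the secondary class is an isomorphism*
$$\kappa:\mathcal S_d\longrightarrow K^1(\mathbb T^d)/\Gamma\cong\bigoplus_{j\ge2}\bigl(\mathbb Z/2^{j-1}\bigr)^{\binom d{2j+1}}.$$

### 5.1 Proof of the main theorem

The description of the quotient is Proposition 4.

For surjectivity, represent a given class of $K^1(\mathbb T^d)$ by a matrix $y$ over $R$ which is pointwise invertible. After scaling, $y^*y>1$. By (F2), there is $x$ satisfying (3), and the complement of this frame has the required class.

For injectivity, let $e=\binom xy$ present $M$, and suppose that $[e]\in\Gamma$. We are free to pad $e$ and to apply isometries of $I_{N,k}$. We must show that $e^\perp$ becomes trivial.

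*Step 1. We arrange that $a_0y+(a_0y)^*>0$ for some $a_0\in\mathrm{SL}_k(R)$.*

By Lemma 4, we may assume $[y]=0$. After padding, there is a path $y_s$ from $1$ to $y$ in $\mathrm{GL}_k(C(\mathbb T^d))$. Write $\det y_s=e^{f_s}$ continuously, with $f_0=0$. Further padding increases $k$ and leaves $f_s$ unchanged, so we may assume $|\operatorname{Im}f_1|<k\pi/2$.

The path $e^{f_s/k}y_s^{-1}$ shows that $e^{f_1/k}y^{-1}$ lies in the identity component of $\mathrm{SL}_k(C(\mathbb T^d))$. It is therefore a product of elementary matrices [18, §7]. Approximate their off-diagonal entries by Laurent polynomials. This gives $a_0\in\mathrm{SL}_k(R)$ with $a_0y$ uniformly close to the scalar $e^{f_1/k}$, whose real part is positive.

*Step 2. We arrange that $x$ has a left inverse over $R$ and that $y+y^*>2$.*

For $a\in\mathrm{GL}_k(R)$, put $a_\pm:=\frac12(a\pm(a^*)^{-1})$. Then
$$\begin{pmatrix}a_+&a_-\\a_-&a_+\end{pmatrix}\in\mathrm U(k,k;R).$$
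Pad $x$ by $k$ zero rows, and let this matrix act on these rows and on $y$. The effect is
$$x\longmapsto\binom x{a_-y},\qquad y\longmapsto a_+y.$$

First take $a=2$. The new $x$ is $\binom x{3y/4}$, which has a left inverse by (3), and $y$ is merely rescaled. Next take $a=Ta_0$, with $T>0$ a large constant. Left invertibility persists. The new $y$ is $\frac T2a_0y+O(T^{-1})$, so it satisfies $y+y^*>2$.

*Step 3. After padding, we construct a matrix $\ell$ with $k$ columns such that*
$$\ell^*\eta\ell=0,\qquad\ell^*\eta e=\ell^*\eta e_0=-1.\tag{4}$$

By (3) and Step 2,
$$(y-1)^*(y-1)=x^*x+2-y-y^*<x^*x.$$
Hence the continuous matrix $c_0:=(y-1)(x^*x)^{-1}x^*$ satisfies $c_0x=y-1$ and $\|c_0\|<1$. Let $x'$ be a left inverse of $x$ over $R$, and let $c_1$ be a Laurent polynomial approximation of $c_0$. Set
$$c:=c_1+(y-1-c_1x)x'.$$
This matrix has entries in $R$, and $cx=y-1$ holds exactly. Since $c-c_0=(c_1-c_0)(1-xx')$, we have $\|c\|<1$ if the approximation is good enough.

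By (F2), $1-cc^*=h^*h$ for some $h$ over $R$. Pad $x$ by as many zero rows as $h$ has rows, and take
$$e=\begin{pmatrix}x\\0\\y\end{pmatrix},\qquad\ell:=\begin{pmatrix}c^*\\h\\1\end{pmatrix}.$$
Then (4) holds.

*Step 4. We compare the complements of $e$ and $e_0$.*

This is the usual argument behind Eichler's transvections. By (4), the columns of $e-\ell$ are orthonormal and orthogonal to those of $e$. So the columns of $e$ and $\ell$ span a summand $S\cong I_{k,k}$, and $e^\perp\cong I_k\perp S^\perp$. Also by (4), $\ell^\perp=\ell R^k\oplus S^\perp$. Therefore,
$$e^\perp\cong I_k\perp\bigl(\ell^\perp/\ell R^k\bigr).$$
The same reasoning applies to $e_0$, with the same right-hand side. Thus $e^\perp\cong e_0^\perp$, which is trivial. ∎

### 5.2 Corollaries to the main theorem

**Corollary 1 (Fixed unit cell).** *If $d\le4$, then for every strictly local ground state $P$, some $P\oplus1_m$ has a compact Wannier basis for $\mathbb Z^d$. For every $d\ge5$, there is a $P$ such that no $P\oplus1_m$ has one.*

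*Proof.* By Theorem 3, $\mathcal S_d=0$ if and only if $d\le4$. Now apply Proposition 1. ∎

**Corollary 2 (Arbitrary unit cell).** *A strictly local ground state $P$ has a compact Wannier basis for some sublattice of finite index if and only if $\kappa_{\mathrm s}(P)=0$. This holds for all $P$ if and only if $d$ is even or $d\le3$.*

*Proof.* Let $e=\binom xy$ present $M_P$, and let $\Lambda$ have index $D$. Then $\operatorname{res}e$ presents $\operatorname{res}M_P$. Let $\pi$ be the covering of Brillouin tori dual to $\Lambda\subseteq\mathbb Z^d$.

The matrix $(\operatorname{res}y)(\pi(z))$ is conjugate to $\bigoplus_{\chi\in\ker\pi}y(\chi z)$. The conjugating unitary is continuous in $z$: it has entries $D^{-1/2}(\chi z)^b$, where $b$ runs over the coset representatives. As translations of the torus are homotopic to the identity, we obtain
$$\pi^*[\operatorname{res}y]=D\,[y].\tag{5}$$

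The map $\pi^*$ preserves the exterior degree and multiplies the top class by $\pm D$. So restriction preserves $\kappa_{\mathrm s}$ up to sign, which proves necessity.

For $\Lambda=L\mathbb Z^d$, Equation (5) shows that restriction multiplies the coefficient of $t_I$ by $L^{d-|I|}$. Taking $L=2^d$ annihilates all weak invariants. If $\kappa_{\mathrm s}(P)=0$, then $\operatorname{res}M_P$ is stably trivial by Theorem 3, and Proposition 2 applies. The last assertion follows from Example 1. ∎

**Corollary 3 (Unitary extension and wavelets).** *Let $d=2$ and $\mathbb K=\mathbb R$ or $\mathbb C$.*

1. *Every matrix $v$ over $R$ with $v^*v=1$ can be completed to a square unitary matrix over $R$.*
2. *Let $\varphi$ be a compactly supported $\mathbb K$-valued orthonormal scaling function of a multiresolution analysis $(V_j)$ of $L^2(\mathbb R^2)$, with expanding integer dilation matrix $\Delta$. There are $|\det\Delta|-1$ compactly supported $\mathbb K$-valued functions whose integer translates form an orthonormal basis of $V_1\ominus V_0$. They generate an orthonormal wavelet basis.*

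*Proof.* By Theorem 1, $1-vv^*=WW^*$ with $W^*W=1$. Then $(v,W)$ is unitary.

For the second part, put $D:=|\det\Delta|$. The functions $D^{1/2}\varphi(\Delta\,\cdot-n)$, $n\in\mathbb Z^2$, are an orthonormal basis of $V_1$. Sorting $n$ by cosets of $\Delta\mathbb Z^2$ identifies $V_1$ with $\ell^2(\mathbb Z^2)\otimes\mathbb K^D$, compatibly with integer translations. Since $\varphi$ has compact support, it corresponds to some $v\in R^D$, and the orthonormality of its translates means $v^*v=1$. The remaining $D-1$ columns of a unitary completion give the required functions. ∎

**Remark 1.** In any dimension, the complement of such a $v$ is stably trivial. By Proposition 2, $V_1\ominus V_0$ thus always has an orthonormal basis consisting of the $L\mathbb Z^d$-translates of finitely many compactly supported functions, for some $L$.

## 6 Discussion

### 6.1 The nature of the obstruction

Let $P$ be as in Example 1. Let the columns of $X$ be an $R$-basis of $M_P$, and put $G:=X^*X$. Then $X$ gives compactly supported, non-orthogonal Wannier functions, whose dual basis $XG^{-1}$ is also compactly supported. The matrix $XG^{-1/2}$ gives orthonormal Wannier functions with exponential decay. In particular, the Bloch bundle is trivial, and the bulk class in the sense of [1] is that of an atomic insulator. Only the combination of orthonormality and compact support is obstructed.

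### 6.2 The role of the bulk-boundary map

For the completed algebras, removing two lattice directions sends $t_1t_2$ to a generator of $K^0(\mathrm{pt})$. For the uncompleted algebras, it is $\theta$ that is sent to a generator of $W(\mathbb C)$, and the signature class of $\theta$ is $\pm2t_1t_2$. Each pair of dimensions thus contributes a factor of two. The first factor is absorbed by the relation $\Sigma=n-2[E_-]$. The second survives, which is why the obstruction begins in dimension five.

### 6.3 Remaining questions

For $d\ge3$, we have not decided whether a stably trivial positive form is trivial without a change of unit cell. This is equivalent to the unitary extension problem in three or more variables, on which the stable invariant $\kappa$ gives no information.

Our results also concern periodic ground states and periodic bases, and the classification is for the charge-conserving class $A$. The disordered systems and the other symmetry classes of [1] would require the corresponding Witt groups in place of Theorem 2.

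## References

1. A. Alldridge, C. Max, M. R. Zirnbauer, Bulk-boundary correspondence for disordered free-fermion topological phases. *Commun. Math. Phys.* 377 (2020), 1761–1821.
2. M. F. Atiyah, R. Bott, A. Shapiro, Clifford modules. *Topology* 3, suppl. 1 (1964), 3–38.
3. S. Bachmann, Z. Du, M. Fraas, Free fermion frustration-free models have zero Hall conductance. arXiv:2610.21172.
4. H. Bass, A. Heller, R. G. Swan, The Whitehead group of a polynomial extension. *Publ. Math. IHÉS* 22 (1964), 61–79.
5. A. Bols, Localization dichotomy for Hall insulators on the lattice. arXiv:2610.08278.
6. L. Chen, T. Mazaheri, A. Seidel, X. Tang, The impossibility of exactly flat non-trivial Chern bands in strictly local periodic tight binding models. *J. Phys. A* 47 (2014), 152001.
7. M. A. Dritschel, On factorization of trigonometric polynomials. *Integral Equations Operator Theory* 49 (2004), 11–42.
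8. J. Dubail, N. Read, Tensor network trial states for chiral topological phases in two dimensions and a no-go theorem in any dimension. *Phys. Rev. B* 92 (2015), 205307.
9. I. M. Gelfand, A. S. Mishchenko, Quadratic forms over commutative group rings and the $K$-theory. *Funct. Anal. Appl.* 3 (1969), 277–281.
10. J. Haah, Topological phases of unitary dynamics: classification in Clifford category. arXiv:2205.09141.
11. P. Hernández, K. Jansen, M. Lüscher, Locality properties of Neuberger's lattice Dirac operator. *Nucl. Phys. B* 552 (1999), 363–378.
12. R.-Q. Jia, C. A. Micchelli, Using the refinement equation for the construction of pre-wavelets V: extensibility of trigonometric polynomials. *Computing* 48 (1992), 61–72.
13. M. Kneser, Strong approximation. *Proc. Sympos. Pure Math.* 9 (1966), 187–196.
14. A. Krivoshein, V. Protasov, M. Skopina, *Multivariate Wavelet Frames*. Springer, 2016.
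15. W. Lawton, S. L. Lee, Z. Shen, An algorithm for matrix extension and wavelet construction. *Math. Comp.* 65 (1996), 723–737.
16. G. Lusztig, Novikov's higher signature and families of elliptic operators. *J. Differential Geom.* 7 (1972), 229–256.
17. R. J. Milgram, A. A. Ranicki, The $L$-theory of Laurent extensions and genus 0 function fields. *J. Reine Angew. Math.* 406 (1990), 121–166.
18. J. Milnor, *Introduction to Algebraic K-Theory*. Princeton University Press, 1971.
19. D. Monaco, G. Panati, A. Pisante, S. Teufel, Optimal decay of Wannier functions in Chern and quantum Hall insulators. *Commun. Math. Phys.* 359 (2018), 61–100.
20. R. Parimala, Failure of a quadratic analogue of Serre's conjecture. *Amer. J. Math.* 100 (1978), 913–924.
21. A. A. Ranicki, Algebraic $L$-theory II: Laurent extensions. *Proc. London Math. Soc.* (3) 27 (1973), 126–158.
22. A. A. Ranicki, The algebraic theory of surgery I. *Proc. London Math. Soc.* (3) 40 (1980), 87–192.
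23. N. Read, Compactly supported Wannier functions and algebraic $K$-theory. *Phys. Rev. B* 95 (2017), 115309.
24. M. Rosenblum, Vectorial Toeplitz operators and the Fejér–Riesz theorem. *J. Math. Anal. Appl.* 23 (1968), 139–147.
25. P. Sathe, F. Harper, R. Roy, Compactly supported Wannier functions and strictly local projectors. *J. Phys. A* 54 (2021), 335302.
26. R. G. Swan, Projective modules over Laurent polynomial rings. *Trans. Amer. Math. Soc.* 237 (1978), 111–120.
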